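\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{The Diameter of Planar Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the size of a random branched polymer made of $n$ hard discs in the
plane. The contact measure of two polymers enters as the boundary term in
Gauss's theorem, and each choice of vector field yields an exact identity.
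Adapting the field to the highest and the lowest disc, we show that the
diameter exceeds $r$ with probability at most $6\exp(-c\,r^{25}/n^{24})$.
Hence planar branched polymers are sub-ballistic, with size exponent at most
$24/25$. The method also gives the exact expected number of vertices of the
convex hull.
\end{abstract}

\maketitle

\section{Introduction}

A branched polymer is a configuration of $n$ non-overlapping balls whose
contacts form a tree. In 1981, Parisi and Sourlas \cite{PS81} used
supersymmetry to relate branched polymers in dimension $D$ to the Lee--Yang
edge singularity in dimension $D-2$. Brydges and Imbrie \cite{BI03} turned
this dimensional reduction into a theorem, and so computed the volume of the
space of polymers for $D=2$ and $D=3$.

For all its strength, dimensional reduction does not give the \emph{size} of a
planar polymer. The diameter is expected to grow like $n^\nu$, and the
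exponent $\nu$ is tied to the counting exponent $\theta$ by the
Parisi--Sourlas relation
\begin{equation}\label{eq:PS}
  \theta=(D-2)\,\nu+1 .
\end{equation}
For $D=2$, the size exponent drops out. Kenyon and Winkler \cite{KW09} proved
that the expected diameter has order $\sqrt n$ for $D=3$, and posed the planar
case as an open problem. Simulations of lattice models suggest
$\nu\approx0.64$ \cite{HNG05}. As far as we know, nothing has been proved
beyond the trivial bounds $\sqrt n\le\diam\le n$, not even that the diameter
is typically $o(n)$.

We use an instance of Gauss's theorem, which can be phrased in the language of
Alldridge, Hilgert and Palzer \cite{AHP12}.
A Berezin integral over a domain with corners depends on a \emph{retraction}
onto the underlying manifold, and a change of retraction produces explicit
integrals over the faces. We apply this to the domain of those translations
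which keep two polymers apart. Its faces parametrise the ways of joining the
two by one bond. A retraction amounts to a vector field $V$, and one obtains
(Corollary~\ref{cor:cut})
\begin{equation}\label{eq:intro}
  \EE_n\sum_{b}\langle e_b,V(A_b,B_b)\rangle
  =\frac1{2\pi}\sum_{l=1}^{n-1}\frac{n}{l(n-l)}\,
   \EE_{l,n-l}\int_{E(A,B)}\dv_t V(A,B+t)\,dt .
\end{equation}
On the left, $b$ runs through the oriented bonds, $e_b$ is the bond vector,
and $A_b$, $B_b$ are the two pieces left when $b$ is cut. On the right, $A$
and $B$ are \emph{independent} polymers of sizes $l$ and $n-l$, and $E(A,B)$
is the set of translations which make them overlap.

The supersymmetric retraction gives back the formula of Brydges and Imbrie.
However, nothing obliges us to respect supersymmetry. If $V$ is constant along
a path in the tree and zero elsewhere, the left hand side of \eqref{eq:intro}
telescopes. If moreover $\dv V\ge0$, the right hand side can be estimated
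using convex hulls only. We take the path from the lowest to the highest disc.
This leads to our main result (Theorem~\ref{thm:main}): there is $c>0$ such
that
\[
  \PP_n(\diam\ge r)\le 6\exp\Bigl(-c\,\frac{r^{25}}{n^{24}}\Bigr)
  \qquad(n\ge1,\ r>0).
\]
In particular, $\EE_n\diam=O(n^{24/25})$, and the probability of a diameter of
at least $\varepsilon n$ is exponentially small in $n$. This settles the
question of whether planar branched polymers are sub-ballistic, with a power
saving. We do not determine the true exponent, and we do not improve the lower
bound.

The closest earlier work is \cite{BI03,KW09}. Both exploit exact cancellations
between the contributions of different trees, and their enumeration theorem is
indispensable here. Cutting and joining polymers is a standard device, used
for instance by Madras \cite{Ma95} to bound $\theta$, and \eqref{eq:intro} is
akin to the virial theorem for hard cores. For lattice trees, Hara and Slade
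\cite{HS92} obtained $\nu=1/4$ in high dimensions. The corresponding question
for self-avoiding walk has a longer history. Duminil-Copin and Hammond
\cite{DH13} proved sub-ballisticity on $\mathbb Z^d$, and Krachun and
Panagiotis \cite{KP23} obtained the bound $O(n/\log n)$ on the hexagonal
lattice. Those arguments rest on the decomposition of a walk into bridges,
which we do not use.

The paper is arranged as follows. Section~\ref{sec:berezin} recalls the
change of retraction formula and applies it to a union of discs. In
Section~\ref{sec:BI} we define polymers, recover the theorem of Brydges and
Imbrie, and prove \eqref{eq:intro}. As an illustration, we count the vertices
of the convex hull. Section~\ref{sec:cut} derives a recursive inequality for
the moments of the width. It is iterated in Section~\ref{sec:scales}, which
contains the main theorem and its corollaries.

\section{The Berezin integral outside a union of discs}\label{sec:berezin}

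We need only the superspace $M=\RR^{2|2}$, with even coordinates
$t=(t_1,t_2)$, odd coordinates $\xi,\eta$, and standard Berezin density
$|D(t,\xi,\eta)|$. The sign is fixed by
$\int_Mg(t)\,\xi\eta\,|D(t,\xi,\eta)|=\int g\,dt$. We write
$e_\theta=(\cos\theta,\sin\theta)$.

\begin{definition}[\cite{AHP12}]
A \emph{retraction} is a morphism $\gamma\colon M\to\RR^2$ which restricts to
the identity of $\RR^2$. The \emph{fibre integral} of a Berezin density
$\omega$ is the density $\gamma_!\omega$ on $\RR^2$ such that
$\int g\,\gamma_!\omega=\int_M\gamma^*(g)\,\omega$ for all
$g\in C_c^\infty(\RR^2)$. For an open subspace $N\subset M$ with underlying
set $N_0$, one puts $\int_{(N,\gamma)}\omega=\int_{N_0}\gamma_!\omega$.
\end{definition}

The retractions of $M$ correspond to the smooth vector fields $V$ on $\RR^2$,
by
\[
  \gamma_V^*(g)=g+\langle V,\nabla g\rangle\,\xi\eta .
\]
The following is the change of variables formula of \cite[\S5]{AHP12} in odd
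dimension two. In this case, only the faces of codimension one contribute.

\begin{theorem}\label{thm:AHP}
Let $\rho_1,\dots,\rho_m$ be smooth functions on $\RR^2$, any subfamily of
which has independent differentials at its common zeros. Let
$N_0=\{\rho_j>0\text{ for all }j\}$ and
$H_j=\{\rho_j=0,\ \rho_i>0\text{ for }i\ne j\}$. For retractions
$\gamma,\gamma'$ and compactly supported $\omega$,
\[
  \int_{(N,\gamma')}\omega-\int_{(N,\gamma)}\omega
  =\sum_j\int_{H_j}
   \gamma_!\bigl((\gamma'^*\rho_j-\gamma^*\rho_j)\,\omega\bigr)\big|_{H_j}.
\]
Here, in local coordinates $(\rho_j,\theta)$, the restriction of
$g\,|d\rho_j\,d\theta|$ to $H_j$ is $g\,|d\theta|$.
\end{theorem}

\begin{definition}
Let $c_1,\dots,c_m\in\RR^2$ be distinct, and let $E$ be the union of the open
unit discs with these centres. Put
$\Theta_j=\{\theta:|c_j+e_\theta-c_i|>1\text{ for all }i\ne j\}$. For a Borel
vector field $V$ which is bounded on $\partial E$, its \emph{boundary term} is
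\[
  \beta_E(V)=\sum_j\int_{\Theta_j}
  \langle e_\theta,V(c_j+e_\theta)\rangle\,d\theta .
\]
\end{definition}

\begin{proposition}\label{prop:beta}
If $V$ is smooth, then $\beta_E(V)=\int_E\dv V\,dt$.
\end{proposition}

\begin{proof}
We may assume that $V$ has compact support. Let $\rho_j=|t-c_j|^2-r^2$. For
all but finitely many $r>0$, no two of the circles $\rho_j=0$ are tangent and
no three meet, so Theorem~\ref{thm:AHP} applies. Take $\gamma=\gamma_0$,
$\gamma'=\gamma_V$ and $\omega=\chi(t)\,|D(t,\xi,\eta)|$, where
$\chi\in C_c^\infty$ equals $1$ near the support of $V$. Then
$\gamma_!\omega=0$ and $\gamma'_!\omega=-\dv V\,|dt|$. Moreover,
\[
  \gamma'^*\rho_j-\gamma^*\rho_j=2\langle t-c_j,V\rangle\,\xi\eta,
  \qquad |dt|=\tfrac12\,|d\rho_j\,d\theta|
\]
in polar coordinates about $c_j$. Since $\int_{\RR^2}\dv V=0$, we obtain
\[
  \int_{\RR^2\setminus N_0}\dv V\,dt
  =\sum_jr\int_{\Theta_j(r)}\langle e_\theta,V(c_j+re_\theta)\rangle\,d\theta ,
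\]
where $\Theta_j(r)$ is defined by
$2r\langle e_\theta,c_i-c_j\rangle<|c_i-c_j|^2$ for all $i\ne j$. Now let
$r\to1$ and use dominated convergence.
\end{proof}

Of course, the proposition is also an instance of Gauss's theorem. In the
language of retractions, the
supersymmetric choice, which we consider next, is only one among many.

\begin{example}\label{ex:polar}
Let $V(t)=(t-c_1)/|t-c_1|^2$. Away from $c_1$, the retraction $\gamma_V$ sends
$|t-c_1|^2$ to the supersymmetric square norm $|t-c_1|^2+2\xi\eta$. This is
the retraction attached to polar coordinates in \cite[\S\S4--5]{AHP12}. Modify
$V$ in the disc $|t-c_1|<\frac12$ so as to make it smooth. This does not change
$V$ on $\partial E$. The divergence is then supported inside $E$ and has
integral $2\pi$. Hence $\beta_E(V)=2\pi$, whatever the other centres are.
\end{example}

\section{The theorem of Brydges and Imbrie}\label{sec:BI}

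\begin{definition}
Let $I$ be a set of $n\ge1$ labels. A \emph{polymer} on $I$ is a family
$(x_i)_{i\in I}$ of points of $\RR^2$, taken up to translation, such that
$|x_i-x_j|\ge1$ for $i\neq j$ and such that the pairs at distance $1$ form a
spanning tree of $I$. These pairs are the \emph{bonds}. We write $\diam$ for
the diameter of the union of the discs of radius $\frac12$ about the $x_i$.

The polymers with a given tree are parametrised by the directions of their
$n-1$ bonds, which range over an open subset of a torus. Let $\mu_I$ be the
measure which is equal to $\prod d\theta/2\pi$ on each of these sets. Let $Z_n$
be its total mass, so that $Z_1=1$. We write $\PP_n=\mu_I/Z_n$, and $\EE_n$ for
the expectation.
\end{definition}

This is the model of \cite{BI03,KW09}. The measure $\mu_I$ is invariant under
rotations. Almost surely, the heights of the centres are distinct and no three
centres are collinear, because each exception is the zero set of a non-zero
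analytic function of the angles.

An oriented bond $b=(i,j)$ has the bond vector $e_b=x_j-x_i$. Cutting it leaves
two polymers, $A_b$ containing $i$ and $B_b$ containing $j$, which we keep in
their relative position.

Conversely, let $A=(x_i)_{i\in J}$ and $B=(y_j)_{j\in I\setminus J}$ be
polymers, placed anywhere in the plane. The translate $B+t$ overlaps $A$
exactly when $t$ lies in the union $E(A,B)$ of the open unit discs with centres
\[
  c_{ij}=x_i-y_j .
\]
These centres are almost surely distinct. Indeed, an equality
$x_i-x_{i'}=y_j-y_{j'}\ne0$ holds for at most one rotation of $B$.

\begin{definition}
A \emph{field} is a Borel function $V(A,B)\in\RR^2$ of two placed polymers with
complementary label sets. It is required to be invariant under their common
translation, and to be bounded on the pairs whose union is a polymer. We write
$\beta(V;A,B)$ for the boundary term of $t\mapsto V(A,B+t)$ with respect to
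$E(A,B)$.
\end{definition}

\begin{proposition}\label{prop:cut}
For any field $V$,
\[
  \int\sum_b\langle e_b,V(A_b,B_b)\rangle\,d\mu_I
  =\frac1{2\pi}\sum_{\emptyset\ne J\subsetneq I}
   \iint\beta(V;A,B)\,d\mu_J(A)\,d\mu_{I\setminus J}(B),
\]
where $b$ runs through the $2(n-1)$ oriented bonds.
\end{proposition}

\begin{proof}
Fix $J$, $i\in J$ and $j\in I\setminus J$. Consider the polymers in which
$b=(i,j)$ is a bond and $A_b$ has the label set $J$. They are the unions of $A$
and $B+c_{ij}+e_\theta$ in which all other distances between the two pieces
exceed $1$. This condition says that $\theta\in\Theta_{ij}$. The bond vector is
$e_\theta$, and by definition $\mu_I$ corresponds to
$\mu_J\otimes\mu_{I\setminus J}\otimes d\theta/2\pi$. It remains to sum over
$i$, $j$ and $J$.
\end{proof}

The first consequence is the known enumeration of planar polymers. We include
the proof, since it is the model for what follows.

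\begin{theorem}[Brydges--Imbrie \cite{BI03}]\label{thm:BI}
We have $Z_n=(n-1)!$.
\end{theorem}

\begin{proof}
Let $n\ge2$ and $I=\{1,\dots,n\}$. If the label $1$ belongs to $A$ and the
label $2$ to $B$, let $d$ be the vector from the first of these centres to the
second, and put $V=d/|d|^2$. Otherwise, put $V=0$. In a polymer, $V(A_b,B_b)$
is non-zero exactly for the bonds of the oriented path from $1$ to $2$. Their
bond vectors add up to $d$, so $\sum_b\langle e_b,V\rangle=1$. By
Example~\ref{ex:polar} and Proposition~\ref{prop:cut},
\[
  Z_n=\sum_{l=1}^{n-1}\binom{n-2}{l-1}Z_lZ_{n-l}.
\]
By induction, each of the $n-1$ summands equals $(n-2)!$.
\end{proof}

We write $\EE_{l,l'}$ for the expectation over independent polymers $A$ and $B$
with the laws $\PP_l$ and $\PP_{l'}$.

\begin{corollary}\label{cor:cut}
If the field $V$ does not depend on the labelling, then
\[
  \EE_n\sum_b\langle e_b,V(A_b,B_b)\rangle
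  =\frac1{2\pi}\sum_{l=1}^{n-1}\frac n{l(n-l)}\,\EE_{l,n-l}\,\beta(V;A,B).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:BI}, $\binom nlZ_lZ_{n-l}/Z_n=n/(l(n-l))$.
\end{proof}

The next example is not needed later. It shows how a field which is not
supersymmetric gives exact information about the shape.

\begin{example}\label{ex:hull}
For $n\ge2$, let $v$ be the number of vertices of the convex hull of the
centres. We claim that
\[
  \EE_nv=2\Bigl(1+\frac12+\dots+\frac1{n-1}\Bigr).
\]
This coincides with Baxter's formula \cite{Ba61} for a planar random walk of
$n-1$ steps.

Let $d=(d_1,d_2)$ be the vector from the lowest centre of $A$ to the lowest
centre of $B$. For $0<\varepsilon<\frac12$, let $\psi_\varepsilon$ be a smooth
probability density supported in $(-\varepsilon,\varepsilon)$. Let $\sigma$ be
a smooth function which agrees with the sign function outside
$(-\frac12,\frac12)$. Put $V=\sigma(d_1)\psi_\varepsilon(d_2)\,(1,0)$. As a
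function of $t$, this field has its divergence supported in one of the discs of
$E(A,B)$, and so $\beta(V;A,B)=2$. The right hand side in
Corollary~\ref{cor:cut} therefore equals $\frac2\pi\sum_{l<n}1/l$.

On the left hand side, fix a polymer and a bond $b$, and average over rotations
of the polymer. The number $d_2$ vanishes exactly when a side of the hull, with
one end in $A_b$ and the other in $B_b$, lies at the bottom. It passes through
zero with speed $|d|$. Thus, as $\varepsilon\to0$, the average of
$\langle e_b,V\rangle$ tends to
$\frac1{2\pi}\sum\langle e_b,d\rangle/|d|^2$, the sum being over these sides.
The averages are bounded in terms of $n$ alone, because distinct centres have
distance at least $1$. On summing over $b$, each side contributes
$\frac1{2\pi}$ for each of its two orientations. Hence the left hand side tends
to $\EE_nv/\pi$, and the claim follows.
\end{example}

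\section{Boundary terms---a single cut}\label{sec:cut}

We measure the size of a polymer by its vertical width. Put
$u_\varphi=(\sin\varphi,\cos\varphi)$, so that $u_0$ points upwards.

\begin{definition}
For a placed polymer $A=(x_i)$ and a unit vector $u$, let
$h_A(u)=\frac12+\max_i\langle x_i,u\rangle$. The \emph{width} in the direction
$u_\varphi$ is
\[
  w_\varphi(A)=h_A(u_\varphi)+h_A(-u_\varphi).
\]
We abbreviate $w=w_0$, and put $m_k(n)=\EE_nw^k$ for integers $k\ge0$.
\end{definition}

Note that $1\le w\le n$. For a pair $(A,B)$, we use the notation
\[
  W=w(A)+w(B),\qquad w_*=\max(w(A),w(B)),\qquad s=h_B(u_0)+h_A(-u_0).
\]
So $s$ is the height of the top of $B$ above the bottom of $A$. Of these three
quantities, only $s$ depends on the relative position of $A$ and $B$. Fix an
integer $k\ge1$, and define the field
\begin{equation}\label{eq:field}
  V(A,B)=\begin{cases}s^{k-1}u_0& s>w_*,\\ 0& s\le w_*.\end{cases}
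\end{equation}

\begin{lemma}\label{la:tele}
For almost every polymer $P$ with $n\ge2$,
\[
  \sum_b\langle e_b,V(A_b,B_b)\rangle=w(P)^k-w(P)^{k-1}.
\]
\end{lemma}

\begin{proof}
The inequality $s>w(B_b)$ says that $A_b$ contains the lowest centre of $P$.
Likewise, $s>w(A_b)$ says that $B_b$ contains the highest one. Both hold exactly
when $b$ lies on the oriented path from the lowest to the highest centre, and
then $s=w(P)$. The vertical components of the bonds of this path add up to
$w(P)-1$.
\end{proof}

We turn to the boundary term. Its integrand has no sign, since $E(A,B)$ may
have many holes and inlets. The divergence of $V$, however, is non-negative.
For $0<\varphi\le\pi/2$, put
\[
  g_\varphi(A)=h_A(u_\varphi)+h_A(u_{-\varphi})-2\cos\varphi\;h_A(u_0).
\]
Since $u_\varphi+u_{-\varphi}=2\cos\varphi\,u_0$, this quantity is invariant
under translations of $A$. Testing the first two terms on the highest centre
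shows that it is non-negative.

\begin{lemma}\label{la:slice}
For $0<\varphi\le\pi/2$ and almost all $A$, $B$,
\[
  \beta(V;A,B)\le
  \frac{g_\varphi(A)+g_\varphi(-B)}{\sin\varphi}\,W^{k-1}
  +2\cot\varphi\;\frac{W^k-w_*^k}{k}.
\]
\end{lemma}

\begin{proof}
Let $h(u)=h_A(u)+h_B(-u)$. Every $t\in E(A,B)$ satisfies
$\langle t,u\rangle<h(u)$ for all unit vectors $u$. The value of $s$ for the
pair $(A,B+t)$ is
\[
  s=t_2+h_B(u_0)+h_A(-u_0)=W-\bigl(h(u_0)-t_2\bigr).
\]
In particular, $s<W$ on $E(A,B)$. Let $\lambda(s)$ be the length of the
horizontal slice of $E(A,B)$ at level $s$. On this slice,
$\pm t_1\sin\varphi+t_2\cos\varphi<h(u_{\pm\varphi})$. Adding the two
inequalities gives
\begin{equation}\label{eq:chord}
  \lambda(s)\le
  \frac{g_\varphi(A)+g_\varphi(-B)+2(W-s)\cos\varphi}{\sin\varphi}
  \qquad(s\le W).
\end{equation}
This also holds for empty slices, as the right hand side is non-negative.

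Let $f$ be smooth and non-decreasing, with $f=0$ on $(-\infty,w_*]$. By
Proposition~\ref{prop:beta} and \eqref{eq:chord}, the boundary term of
$f(s)u_0$ is
\[
  \int_{w_*}^W\lambda(s)f'(s)\,ds
  \le\frac{g_\varphi(A)+g_\varphi(-B)}{\sin\varphi}\,f(W)
     +2\cot\varphi\int_{w_*}^Wf(s)\,ds .
\]
Let $f$ increase pointwise to $s^{k-1}1_{\{s>w_*\}}$. The boundary terms
converge by dominated convergence, and the assertion follows.
\end{proof}

Since $A$ and $B$ are independent and isotropic, we can now eliminate all
directions but the vertical one.

\begin{theorem}\label{thm:rec}
For $n\ge2$ and $k\ge1$,
\begin{equation}\label{eq:rec}
  m_k(n)\le m_{k-1}(n)
  +\frac2{\pi\sqrt k}\sum_{1\le l\le n/2}\frac n{l(n-l)}
   \sqrt{\Lambda_l\,\Lambda'_l}\,,
\end{equation}
where
\[
  \Lambda_l=\sum_{j=0}^k\binom kj m_j(l)\,m_{k-j}(n-l),\qquad
  \Lambda'_l=\sum_{j=1}^k\binom kj m_j(l)\,m_{k-j}(n-l).
\]
\end{theorem}

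\begin{proof}
Fix $1\le l\le n-1$, and write $\EE=\EE_{l,n-l}$. Replacing $A$ by $-A$, or $B$
by $-B$, changes neither $W$ nor the joint law. Moreover,
\[
  g_\varphi(A)+g_\varphi(-A)=w_\varphi(A)+w_{-\varphi}(A)-2\cos\varphi\;w(A).
\]
With $W_\varphi=w_\varphi(A)+w_\varphi(B)$, it follows that
\[
  \EE\bigl[(g_\varphi(A)+g_\varphi(-B))W^{k-1}\bigr]
  =\EE\Bigl[\Bigl(\frac{W_\varphi+W_{-\varphi}}2-W\cos\varphi\Bigr)W^{k-1}\Bigr].
\]
The variables $W_{\pm\varphi}$ have the same law as $W$. By H\"older's
inequality, the right hand side is therefore at most $(1-\cos\varphi)\,\EE W^k$.

Put $\tau=\tan(\varphi/2)\in(0,1]$ and $\Delta=\frac1k\EE(W^k-w_*^k)$. We have
$(1-\cos\varphi)/\sin\varphi=\tau$ and $2\cot\varphi\le1/\tau$, so
Lemma~\ref{la:slice} gives
\[
  \EE\,\beta(V;A,B)\le\tau\,\EE W^k+\Delta/\tau .
\]
As $0<\Delta\le\EE W^k$, we may take $\tau^2=\Delta/\EE W^k$. Together with
Lemma~\ref{la:tele} and Corollary~\ref{cor:cut}, this yields
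\[
  m_k(n)-m_{k-1}(n)\le\frac1{\pi\sqrt k}\sum_{l=1}^{n-1}\frac n{l(n-l)}
  \sqrt{\EE_{l,n-l}W^k\cdot\EE_{l,n-l}(W^k-w_*^k)}\,.
\]
The summands are symmetric under $l\mapsto n-l$, so the sum is at most twice
its part with $l\le n/2$. Finally, independence gives $\EE W^k=\Lambda_l$ and
$\EE(W^k-w_*^k)\le\EE(W^k-w(B)^k)=\Lambda'_l$.
\end{proof}

\begin{remark}
The gain lies in the factor $k^{-1/2}$. A high moment of the width is sensitive
only to nearly vertical stackings of $A$ and $B$, and by \eqref{eq:chord} these
occupy a short slice of $E(A,B)$ on average. The weights $n/(l(n-l))$, on the
other hand, are invariant under a change of scale. This is where
Theorem~\ref{thm:BI} enters.
\end{remark}

\section{Boundary terms---all scales}\label{sec:scales}

In this section, we iterate \eqref{eq:rec}. From now on,
\[
  \nu=\frac{24}{25},\qquad x=\frac ln\in\Bigl(0,\frac12\Bigr].
\]
If $\phi\ge0$ and $\phi(x)/x$ is non-increasing, then
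\begin{equation}\label{eq:sum}
  \sum_{1\le l\le n/2}\frac n{l(n-l)}\,\phi(l/n)
  \le2\int_0^{1/2}\phi(x)\,\frac{dx}x .
\end{equation}
The value of $\nu$ is dictated by the following numerical fact.

\begin{lemma}\label{la:num}
Let $S(x)=x^\nu+(1-x)^\nu$ and
$G(x)=\sqrt{S(x)^{25}\bigl(S(x)^{25}-(1-x)^{24}\bigr)}$. Then
\[
  \frac2{5\pi}\int_0^{1/2}\frac{G(x)}{x(1-x)}\,dx<1 .
\]
\end{lemma}

\begin{proof}
Substitute $y=x/(1-x)\in(0,1]$. Then $dx/(x(1-x))=dy/y$, and
\[
  G=S^{25}\sqrt{1-(1+y^\nu)^{-25}},\qquad
  S^{25}=\frac{(1+y^\nu)^{25}}{(1+y)^{24}} .
\]
Both factors of $G$ increase with $y$. At $y=2^{-j}$, direct evaluation gives
the following upper bounds.
\[
\begin{array}{c|cccccccc}
 j&0&1&2&3&4&5&6&7\\\hline
 G\le&2&1.90&1.66&1.41&1.14&0.89&0.66&0.49
\end{array}
\]
Hence the range $2^{-8}\le y\le1$ contributes at most $10.15\log2<7.04$ to the
integral. For $y\le2^{-8}$, we have $S^{25}\le1.03$ and
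$1-(1+y^\nu)^{-25}\le25y^\nu$. This range contributes at most
$5.15\cdot2^{-3.84}/0.48<0.75$. The total is less than $7.79$, whereas
$5\pi/2>7.85$.
\end{proof}

\begin{proposition}\label{prop:mom}
There is a constant $L$ such that
\begin{equation}\label{eq:mom}
  m_k(n)\le\bigl(L\,k^{1-\nu}n^\nu\bigr)^k\qquad\text{for all }k,n\ge1.
\end{equation}
\end{proposition}

\begin{proof}
There are three steps. The first one fixes the exponent, and the other two
pass to higher moments.

\emph{Step 1. There is $L_0$ with $m_k(n)\le(L_0n^\nu)^k$ for $k\le25$ and all
$n$.} By Jensen's inequality, it suffices to treat $k=25$. Put
\[
  q_n=\frac2{5\pi}\sum_{1\le l\le n/2}\frac n{l(n-l)}\,G(l/n).
\]
The function $G(x)/(x(1-x))$ is continuous on $(0,\frac12]$, and it is
$O(x^{\nu/2-1})$ at $0$. So the Riemann sums $q_n$ converge to the quantity in
Lemma~\ref{la:num}. Hence there is $L_0>1$ such that $q_n\le1-1/L_0$ for all
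$n>L_0$.

For $n\le L_0$, the claim follows from $w\le n$. Let $n>L_0$, and assume the
claim for all smaller sizes. With $Q=(L_0n^\nu)^{25}$, the binomial theorem
gives
\[
  \Lambda_l\le Q\,S(x)^{25},\qquad
  \Lambda'_l\le Q\,\bigl(S(x)^{25}-(1-x)^{24}\bigr).
\]
By \eqref{eq:rec}, $m_{25}(n)-m_{24}(n)\le q_nQ$. Suppose that $m_{25}(n)>Q$.
Then $m_{24}(n)\le m_{25}(n)^{24/25}\le m_{25}(n)/L_0$, and therefore
\[
  (1-1/L_0)\,m_{25}(n)\le q_nQ\le(1-1/L_0)\,Q,
\]
a contradiction.

\emph{Step 2. For every $k$, the ratio $m_k(n)/n^{k\nu}$ is bounded in $n$.}
Let $k\ge26$, and assume this for all lower moments. Then there is $C\ge1$ such
that, for all $n$ and $l\le n/2$,
\[
  m_{k-1}(n)\le Cn^{k\nu},\qquad
  \sum_{j=1}^{k-1}\binom kjm_j(l)\,m_{k-j}(n-l)\le C\,n^{k\nu}x^\nu .
\]
We show by induction on $n$ that $m_k(n)\le4Cn^{k\nu}$. The case $n=1$ is
clear. We have $x^{k\nu}+(1-x)^{k\nu}\le1$ and $x^{k\nu}\le2^{-24}x^\nu$. So the
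inductive hypothesis gives
\[
  \Lambda_l\le5C\,n^{k\nu},\qquad
  \Lambda'_l\le(1+2^{-22})\,C\,n^{k\nu}x^\nu ,
\]
whence $\sqrt{\Lambda_l\Lambda'_l}\le3Cn^{k\nu}x^{\nu/2}$. For
$\phi(x)=x^{\nu/2}$, the right hand side of \eqref{eq:sum} is less than
$4/\nu<5$. Since $10/(\pi\sqrt k)<1$, inequality \eqref{eq:rec} gives
$m_k(n)\le Cn^{k\nu}+3Cn^{k\nu}$.

\emph{Step 3. The constants are uniform in $k$.} As $1-\nu<\frac12$, there is
$k_1\ge2$ such that
\begin{equation}\label{eq:k1}
  \frac{4(k+1)^{1-\nu}}{\pi\sqrt k}\Bigl(\frac2\nu+\log k\Bigr)\le\frac12
  \qquad(k\ge k_1).
\end{equation}
By Steps 1 and 2, we can choose $L\ge2$ such that \eqref{eq:mom} holds for
$k<k_1$. For $k\ge k_1$, we argue by induction on $k$ and, for fixed $k$, by
induction on $n$. The case $n=1$ is clear.

Put $Q=(Lk^{1-\nu}n^\nu)^k$ and $p_j(z)=\binom kjz^j(1-z)^{k-j}$, with $0^0=1$.
The inductive hypotheses give
\[
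  \binom kjm_j(l)\,m_{k-j}(n-l)\le Q\;p_j(j/k)^{1-\nu}\,p_j(x)^\nu
  \le Q\,p_j(x)^\nu\qquad(0\le j\le k).
\]
Now $\sum_{j\ge0}p_j(x)=1$ and $\sum_{j\ge1}p_j(x)\le\min(1,kx)$. By H\"older's
inequality,
\[
  \Lambda_l\le Q\,(k+1)^{1-\nu},\qquad
  \Lambda'_l\le Q\,(k+1)^{1-\nu}\min(1,kx)^\nu .
\]
For $\phi(x)=\min(1,kx)^{\nu/2}$, the right hand side of \eqref{eq:sum} is at
most $2(2/\nu+\log k)$. By \eqref{eq:k1}, the last term in \eqref{eq:rec} is
thus at most $Q/2$. Also $m_{k-1}(n)\le Q/L\le Q/2$. Hence $m_k(n)\le Q$.
\end{proof}

\begin{theorem}[Diameter bound]\label{thm:main}
There is $c>0$ such that, for all $n\ge1$ and $r>0$,
\[
  \PP_n(\diam\ge r)\le6\exp\Bigl(-c\,\frac{r^{25}}{n^{24}}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $a>0$, and put $T=(a/(eLn^\nu))^{25}$ and $k=\lfloor T\rfloor$. If $k\ge1$,
then Proposition~\ref{prop:mom} and Markov's inequality give
\[
  \PP_n(w\ge a)\le\bigl(Lk^{1/25}n^\nu/a\bigr)^k\le e^{-k}\le e^{1-T}.
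\]
The bound $e^{1-T}$ holds trivially if $k=0$. Now
$\diam\le\sqrt2\max(w_0,w_{\pi/2})$, and the two widths have the same law.
Taking $a=r/\sqrt2$ proves the theorem with $c=(\sqrt2\,eL)^{-25}$.
\end{proof}

Integrating the bound, or taking $r=\varepsilon n$, we obtain the statements
announced in the introduction.

\begin{corollary}
For every $p>0$, we have $\EE_n\diam^p=O(n^{24p/25})$. For every
$\varepsilon>0$,
\[
  \PP_n(\diam\ge\varepsilon n)\le6\,e^{-c\,\varepsilon^{25}n}.
\]
\end{corollary}

Finally, we pass to the grand canonical ensemble. Give the polymers with a root
and $n-1$ further discs the weight $z^{n-1}/(n-1)!$. By Theorem~\ref{thm:BI},
the critical activity is $z=1$, and for $0<z<1$ the normalised law is
$\PP^z=(1-z)\sum_nz^{n-1}\PP_n$. The next result says that the correlation
length is $O((1-z)^{-24/25})$.

\begin{corollary}
There is $c'>0$ such that, for $0<z<1$ and $r>0$,
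\[
  \PP^z(\diam\ge r)\le9\exp\bigl(-c'(1-z)^{24/25}\,r\bigr).
\]
\end{corollary}

\begin{proof}
Put $n_*=r(1-z)^{-1/25}$ and $T=(1-z)^{24/25}r$. By Theorem~\ref{thm:main}, the
sizes $n\le n_*$ contribute at most $6e^{-cT}$. The larger sizes have total
probability $z^{\lfloor n_*\rfloor}\le e^{1-T}$.
\end{proof}

\end{document}
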